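\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Sph{\mathbb{S}}
\def\cC{\mathcal{C}}
\def\bB{\mathbf{B}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{\textbf{Asymptotic behavior at infinity for Lagrangian mean curvature equations with arbitrary phase in dimension three}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an entire solution of the special Lagrangian equation in $\R^3$ whose gradient grows at most linearly is a quadratic polynomial, for every phase. More generally, a solution of $\sum_i\arctan\lambda_i(D^2u)=f(x)$ in an exterior domain of $\R^3$, where $f$ tends to a constant at a power rate, is asymptotic to a quadratic polynomial as soon as its gradient grows at most linearly. Nothing is assumed about the Hessian. The subcritical phases, for which Hessian estimates are false, are included. This answers in dimension three a question of Bao and Liu \cite{BL}. Known examples show that quadratic growth of $u$ is not enough, and that the exterior theorem fails in dimension five.
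\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 2010, Warren \cite{Warren} introduced a family of equations $F_\tau(\lambda(D^2u))=C_0$, $\tau\in[0,\frac\pi2]$, for gradient graphs $(x,Du(x))$ of extremal volume in $\R^n\times\R^n$. Here $\lambda(D^2u)=(\lambda_1,\dots,\lambda_n)$ denotes the eigenvalues of the Hessian. The family begins with the Monge--Amp\`ere equation at $\tau=0$, and its second half is given by
\[
F_\tau(\lambda)=\begin{cases}
\displaystyle\frac{\sqrt{a^2+1}}{b}\sum_{i=1}^n\arctan\frac{\lambda_i+a-b}{\lambda_i+a+b},&\frac\pi4<\tau<\frac\pi2,\\[3mm]
\displaystyle\sum_{i=1}^n\arctan\lambda_i,&\tau=\frac\pi2,
\end{cases}
\]
with $a=\cot\tau$ and $b=\sqrt{1-a^2}$. At $\tau=\frac\pi2$ one has the special Lagrangian equation of Harvey and Lawson \cite{HL},
\begin{equation}\label{SL}
F(D^2u):=\sum_{i=1}^n\arctan\lambda_i(D^2u)=\Theta .
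\end{equation}
The phase $\Theta$ is called supercritical, critical or subcritical according as $|\Theta|$ is greater than, equal to or less than $\frac{(n-2)\pi}{2}$. The main Bernstein type results for \eqref{SL} are as follows.

\begin{theorem}\label{known}
A smooth solution of \eqref{SL} in $\R^n$ is a quadratic polynomial in each of the following cases:
\begin{enumerate}
\item the phase is supercritical \cite{Yuan06};
\item the phase is critical and $|u|\le C(1+|x|^2)$ \cite{WY09,WY10,WdY14};
\item $u$ is convex, or $n\le4$ and $D^2u$ is bounded below \cite{Yuan02,NV13}.
\end{enumerate}
\end{theorem}

At the critical phase the growth condition cannot be dropped \cite{Warren16,CLi}. Warren and Yuan \cite{WY08} treated gradients of small linear growth under an additional constraint on the eigenvalues; see also Ding \cite{Ding}. In exterior domains, Caffarelli and Li \cite{CL} proved quadratic asymptotics for the Monge--Amp\`ere equation, and Li, Li and Yuan \cite{LLY} did so for \eqref{SL} in cases 1 and 3. Finer expansions are given in \cite{LB}. Perturbed right hand sides were treated by Bao, Li and Zhang \cite{BLZ} for $\tau=0$. Bao and Liu \cite{BL} treated $0<\tau\le\frac\pi4$, assuming linear growth of $Du$ or quadratic growth of $u$, and they asked what happens for $\frac\pi4<\tau\le\frac\pi2$ \cite[Remark 1.18]{BL}.

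All these results use either convexity of the level set of the operator or a pointwise restriction on the Hessian. At a subcritical phase the level set is not convex, and the usual passage from a growth condition to a bounded Hessian breaks down. Already in $\R^3$, the gradient does not control the Hessian in the interior, by Nadirashvili--Vl\u adu\c t \cite{NV10} and Wang--Yuan \cite{WdY13}. The oscillation does not control the gradient either, by Fan--Li--Wang \cite{FLW}. Recent positive results in this range assume semiconvexity \cite{Fan} or small height \cite{LW}.

Our purpose is to show that in dimension three, linear growth of the gradient nevertheless determines the behavior at infinity for every phase. From now on $n=3$, so the subcritical range is $|\Theta|<\frac\pi2$. We write $\mathtt{Sym}(3)$ for the space of real symmetric $3\times3$ matrices.

We begin with a constant right hand side.

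\begin{theorem}[Bernstein Theorem]\label{entire}
Let $u\in C^4(\R^3)$ be a solution of \eqref{SL} with any constant $\Theta$. If
\begin{equation}\label{liminf}
\liminf_{R\to\infty}\frac1R\sup_{B_R}|Du|<\infty,
\end{equation}
then $u$ is a quadratic polynomial.
\end{theorem}

Second, we consider the Lagrangian mean curvature equation
\begin{equation}\label{LMC}
F(D^2u)=f(x)\quad\text{in}\quad\R^3\setminus\overline{B_1},
\end{equation}
where $f\in C^m$ for some $m\ge2$ and, for some $\zeta>0$,
\begin{equation}\label{decay}
\limsup_{|x|\to\infty}|x|^{\zeta+k}\big|D^k(f(x)-f(\infty))\big|<\infty,\quad k=0,1,\dots,m.
\end{equation}
For $s>0$ put
\[
\rho_s(x)=\begin{cases}|x|^{2-\min\{s,3\}},&s\notin\{1,2,3\},\\ |x|^{2-s}\ln|x|,&s\in\{1,2,3\}.\end{cases}
\]

\begin{theorem}[Linear Growth of Gradient]\label{exterior}
Let $u\in C^4(\R^3\setminus\overline{B_1})$ be a solution of \eqref{LMC}, where $f$ satisfies \eqref{decay} with any limit $f(\infty)$. Assume that for some constant $K$,
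\begin{equation}\label{linear}
|Du(x)|\le K|x|,\quad|x|\ge2.
\end{equation}
Then there exist $\gamma\in\R$, $\beta\in\R^3$ and $A\in\mathtt{Sym}(3)$ with $F(A)=f(\infty)$ such that
\begin{equation}\label{expansion}
\limsup_{|x|\to\infty}\frac{|x|^k}{\rho_\zeta(x)}\left|D^k\Big(u(x)-\big(\tfrac12x^TAx+\beta\cdot x+\gamma\big)\Big)\right|<\infty,\quad k=0,1,\dots,m+1.
\end{equation}
\end{theorem}

Conversely, \eqref{expansion} with $k=1$ implies \eqref{linear}, so the hypothesis is also necessary. When $f$ is constant, or when $\zeta>3$, the remainder has the order $|x|^{-1}$ of the fundamental solution. A change of the unknown gives the rest of the range in the question of Bao and Liu.

\begin{corollary}\label{tau}
Let $\frac\pi4<\tau<\frac\pi2$, and let $u\in C^4(\R^3\setminus\overline{B_1})$ be a classical solution of $F_\tau(\lambda(D^2u))=f(x)$. If \eqref{decay} and \eqref{linear} hold, then \eqref{expansion} holds for some $\gamma$, $\beta$ and $A$.
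\end{corollary}

Next, in the subcritical range it is enough to have linear growth in an integral sense. It is also enough to have quadratic growth of $u$, provided that $\Delta u$ is bounded below.

\begin{theorem}[Weaker Growth Conditions]\label{weak}
If $|f(\infty)|<\frac\pi2$, then \eqref{linear} may be replaced in Theorem \ref{exterior} by either of the following conditions:
\begin{enumerate}[(i)]
\item $\displaystyle\limsup_{R\to\infty}R^{-3-p}\int_{B_{2R}\setminus B_R}|Du|^p\,dx<\infty$ for some $p>1$;
\item $u(x)\le C|x|^2$ and $\Delta u(x)\ge-C$ for $|x|\ge2$.
\end{enumerate}
If $|\Theta|<\frac\pi2$, then \eqref{liminf} may be replaced in Theorem \ref{entire} by
\[
\liminf_{R\to\infty}R^{-3-p}\int_{B_R}|Du|^p\,dx<\infty\quad\text{for some }p>1.
\]
\end{theorem}

\begin{remark}
Quadratic growth of $u$ alone is not enough, in contrast with \cite{BL} and with case 2 of Theorem \ref{known}. For each $|\Theta|<\frac\pi2$, the function
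\[
\frac{\tan\Theta}{2}(x_1^2+x_2^2)+\frac{\sec\Theta}{2}\big((x_1^2-x_2^2)\cos2x_3-2x_1x_2\sin2x_3\big)
\]
solves \eqref{SL} in $\R^3$ \cite{FLW}. It grows quadratically, and two of its three first derivatives grow linearly. The solution $\mathrm{Re}(x_1+ix_2)^3+\frac12x_3^2\tan\Theta$ has constant Laplacian. So neither half of condition (ii) can be removed. In both examples the gradient grows quadratically. We do not decide what happens for growth rates of the gradient strictly between linear and quadratic.
\end{remark}

\begin{remark}
A restriction on the dimension is needed. Bhattacharya, Orriols and Skorobogatova \cite{BOS} constructed a non-quadratic solution of \eqref{SL} with $\Theta=0$ which is analytic in $\R^5\setminus\{0\}$ and homogeneous of degree two. Hence Theorem \ref{exterior} is false for $n=5$. Our method does not settle the case $n=4$.
\end{remark}

We use the blow-down scheme of Yuan \cite{Yuan01,Yuan02}. When the Hessian is bounded, a tangent cone at infinity is a Lipschitz graph. Its link is then a smooth two-sphere, and such cones are known to be flat \cite{Barbosa,FC,Yuan01,Haskins}. Under \eqref{linear}, the tangent cone is only a weak limit of graphs. A priori it may be singular, it may have vertical pieces with multiplicity, and its link may have positive genus. The main new step is Theorem \ref{cone}, where these possibilities are excluded. We show that if the projection to the base collapses a curve of the link, then the Lagrangian condition and the sign of the Jacobian force the cone to contain a straight vertical segment. By unique continuation it then contains a whole plane with a vertical direction, and this contradicts the growth condition.

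The paper is arranged as follows. In Section \ref{sec-const} we bound the volume of gradient graphs, classify their tangent cones and prove Theorem \ref{entire}. In Section \ref{sec-hess} we show that the Hessian of an exterior solution converges at a power rate. Section \ref{sec-exp} identifies the lower order terms. Section \ref{sec-int} contains two interior estimates and the proof of Theorem \ref{weak}.

\section{Constant Right Hand Side Situation}\label{sec-const}

In this section we prove Theorem \ref{entire}. The lemmas allow a variable phase, since they will be used again in Section \ref{sec-hess}.

Points of $\C^3$ are written $X=(x,y)=x+iy$. Balls in $\C^3$ are denoted by $\bB_r$, and $J$ is multiplication by $i$. A vector of the form $(0,y)$ is called vertical. We put $dx=dx_1\wedge dx_2\wedge dx_3$ and
\[
\Omega_\Theta=\mathrm{Re}\big(e^{-i\Theta}dz_1\wedge dz_2\wedge dz_3\big).
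\]
The form $\Omega_\Theta$ has comass one, and the planes that it calibrates are Lagrangian \cite{HL}.

Let $L$ be the gradient graph of a $C^4$ function $u$, oriented by $dx$, and let $f=F(D^2u)$. The volume element of $L$ is $d\mu=V\,dx$, where $V=\prod_i\sqrt{1+\lambda_i^2}$. Let $\sigma_k$ be the $k$-th elementary symmetric function of $\lambda(D^2u)$. From $\det(I+iD^2u)=Ve^{if}$ we get
\begin{equation}\label{algebra}
V\cos f=1-\sigma_2,\qquad V\sin f=\sigma_1-\sigma_3,\qquad\Omega_\Theta|_L=\cos(f-\Theta)\,d\mu.
\end{equation}
The mean curvature vector of $L$ is $H=J\nabla_Lf$ \cite{HL}, so $|H|\le|Df|$.

We use the compactness theorem for integral currents and the monotonicity formula as they appear in \cite{Simon}. In particular, if $X\in L$, $0<\delta\le1$, and $L$ has no boundary and satisfies $|H|\le\Lambda$ in $\bB_\delta(X)$, then
\begin{equation}\label{lower}
\mu(L\cap\bB_\delta(X))\ge c(\Lambda)\delta^3.
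\end{equation}

We also need the following result of Bellettini and Rivi\`ere \cite{BR}; see \cite{DSS} for a more general theorem.

\begin{theorem}[Regularity of Links]\label{link}
Let $\cC$ be a three-dimensional locally integral current without boundary in $\C^3$, which is invariant under dilations and calibrated by $\Omega_\Theta$. Then $\spt\cC\cap\Sph^5$ is the disjoint union of a finite set $S$ and a smooth embedded minimal Legendrian surface $M$. The current $\cC$ is given by integration over the cone on $M$, with a locally constant positive integer multiplicity.
\end{theorem}

The surface $M$ is real analytic, because it is minimal.

\subsection{Volume Estimates and Tangent Cones}

The volume bound comes from the divergence structure of the $\sigma_k$. The same structure is used at critical and supercritical phases in \cite{WY09,WY10,WdY14}.

\begin{lemma}\label{volume}
Let $u\in C^4(B_2)$ and $f=F(D^2u)$.
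\begin{enumerate}[(i)]
\item There is an absolute constant $C$ such that, for all $\eta\in C_c^2(B_2)$,
\[
\Big|\int\eta V\cos f\,dx\Big|\le\int|\eta|\,dx+C\int|D^2\eta||Du|^2dx.
\]
\item If $|Du|\le K$, $\|f\|_{C^2}\le\Lambda$ and $\osc f\le\frac\pi4$ in $B_2$, then $\int_{B_1}V\,dx\le C(K,\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{algebra} and the identity $2\sigma_2=\partial_{ij}(u_iu_j)-\Delta|Du|^2$.

For (ii), suppose first that $f$ vanishes somewhere. Then $\cos f\ge1/\sqrt2$ in $B_2$, and (i) gives the result. Otherwise we may assume $f>0$, after replacing $u$ by $-u$ if necessary.

Let $\lambda_1\ge\lambda_2\ge\lambda_3$, $\theta_i=\arctan\lambda_i$ and $N=\max\{-\lambda_3,0\}$. Note that $\lambda_1>0$. If $N\le\lambda_1$, then $V\ge N^2$. If $N>\lambda_1$, then $\theta_1+\theta_3<0$, so that $0<f<\theta_2\le\theta_1<\frac\pi2$ and $V\ge N/\cos^2f$. In both cases
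\[
|D^2u|\le\sum_i|\lambda_i|\le\Delta u+4N\le\Delta u+4\sqrt V+4V\cos^2f.
\]
Fix $\xi\in C_c^\infty(B_2)$ with $0\le\xi\le1$ and $\xi=1$ on $B_1$. We multiply by $\xi^2$, integrate the term $\Delta u$ by parts, and apply (i) with $\eta=\xi^2\cos f$. This gives
\begin{equation}\label{W21}
\int\xi^2|D^2u|\,dx\le C+C\Big(\int\xi^4V\,dx\Big)^{1/2}.
\end{equation}

The cofactor matrix of $D^2u$ is $U^{ij}=\frac12\epsilon^{ikl}\epsilon^{jpq}\partial_p(u_ku_{lq})$, and it is divergence free. Hence, for $\eta\in C_c^\infty(B_2)$ and by approximation for $\eta\in C_c^2(B_2)$,
\begin{equation}\label{sigma3}
3\int\eta\sigma_3\,dx=\int uU^{ij}\eta_{ij}\,dx=-\frac12\epsilon^{ikl}\epsilon^{jpq}\int\eta_{ij}u_ku_pu_{lq}\,dx.
\end{equation}
By \eqref{algebra} we have $V=V\cos^2f+(\sigma_1-\sigma_3)\sin f$. We multiply by $\xi^4$ and integrate. The first term is bounded by (i), the term with $\sigma_1$ by one integration by parts, and the term with $\sigma_3$ by \eqref{sigma3}. Since $|D^2(\xi^4\sin f)|\le C\xi^2$, we obtain
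\[
\int\xi^4V\,dx\le C+C\int\xi^2|D^2u|\,dx.
\]
Together with \eqref{W21}, this proves (ii).
\end{proof}

\begin{lemma}\label{blowdown}
Let $L$ be the gradient graph of a $C^4$ function over $\R^3$ or over $\{|x|\ge2\}$, whose phase $f$ tends to $\Theta$ at infinity. Assume that
\[
\mu(L\cap\bB_R)\le CR^3\quad\text{for all }R\ge1,\qquad\int_{L\setminus\bB_1}|H||X|^{-2}d\mu<\infty.
\]
Then every sequence $R_j\to\infty$ has a subsequence along which the currents $T_j=R_j^{-1}L$ converge to a locally integral current $\cC$ without boundary, and $\|T_j\|\to\|\cC\|$ as Radon measures. The current $\cC$ is invariant under dilations, is calibrated by $\Omega_\Theta$, and satisfies $\<dx,\vec\cC\,\>\ge0$ almost everywhere.
\end{lemma}

\begin{proof}
The masses of the $T_j$ are locally bounded, and the mass of $\partial T_j$ tends to zero. So a subsequence converges to some $\cC$ with $\partial\cC=0$. Let $\eta\in C_c^\infty(\C^3)$, $\eta\ge0$. From $T_j(\eta\,dx)\ge0$ we get $\<dx,\vec\cC\,\>\ge0$. By \eqref{algebra} and the volume bound, $\|T_j\|(\eta)-T_j(\eta\Omega_\Theta)\to0$. Thus
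\[
\|\cC\|(\eta)\le\lim_j\|T_j\|(\eta)=\cC(\eta\Omega_\Theta)\le\|\cC\|(\eta).
\]
It follows that $\cC$ is calibrated and that the measures converge.

The vector field $Y=|X|^{-3}X$ satisfies $\mathrm{div}_LY=3|X^\perp|^2|X|^{-5}$. Fix $r_0$ large. For $R>r_0$ take a cutoff $\chi$ which vanishes near $\partial L\cup\overline{\bB_1}$ and outside $\bB_{2R}$, and equals one on $\bB_R\setminus\bB_{r_0}$. We choose it independent of $R$ in $\bB_{r_0}$, with $|D\chi|\le C/R$ outside $\bB_R$. The first variation formula for $\chi Y$ gives
\[
3\int_L\chi\frac{|X^\perp|^2}{|X|^5}\,d\mu\le\int_L\big(|D\chi|+\chi|H|\big)|X|^{-2}d\mu\le C,
\]
with $C$ independent of $R$. The measure $|X^\perp|^2|X|^{-5}d\mu$ is scale invariant, so $\int|X^\perp|^2d\|T_j\|\to0$ on compact subsets of $\C^3\setminus\{0\}$. Since $|X\wedge\vec T_j|=|X^\perp|$, the Cauchy--Schwarz inequality and the mass bound show that $\cC(\iota_X\varpi)=0$ for every compactly supported $4$-form $\varpi$. By Cartan's formula and $\partial\cC=0$, the Lie derivative of $\cC$ along the position field vanishes. Hence $\cC$ is invariant under dilations.
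\end{proof}

\subsection{Rigidity of Weakly Graphical Cones}

\begin{theorem}\label{cone}
Let $\cC$ be as in Theorem \ref{link}, and assume that
\begin{enumerate}[(a)]
\item $\spt\cC\subset\{|y|\le K|x|\}$;
\item $\cC(h(x)\,dx)=\int_{\R^3}h\,dx$ for every $h\in C_c^\infty(\R^3)$;
\item $\<dx,\vec\cC\,\>\ge0$ almost everywhere.
\end{enumerate}
Then $\cC$ is a plane $\{y=Ax\}$ with multiplicity one, where $A\in\mathtt{Sym}(3)$ and $\|A\|\le K$.
\end{theorem}

\begin{proof}
Let $M$ and $S$ be given by Theorem \ref{link}, and let $\mathfrak m$ be the multiplicity. By (a), the map
\[
\psi:M\cup S\to\Sph^2,\qquad\psi(x,y)=\frac{x}{|x|},
\]
is continuous, and it is analytic on $M$. We orient $M$ as the link of $\cC$. On the cone we have $dx=|x|^2\,d|x|\wedge\psi^*(d\mathrm{vol}_{\Sph^2})$, so (c) says that the Jacobian of $\psi$ is nonnegative on $M$. By (b), the area formula and Sard's theorem,
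\begin{equation}\label{degree}
\sum_{P\in M,\ \psi(P)=e}\mathfrak m(P)=1\quad\text{for almost every }e\in\Sph^2.
\end{equation}

\medskip
\textit{Step 1: The cone on $M$ contains no vertical segment.}

Suppose that it contains a segment through $X_0$ with direction $(0,v)\neq0$. Let $M_0$ be the component of $M$ whose cone contains this segment. By (a), the vectors $X_0$ and $(0,v)$ are independent. They span a two-plane $E$, and the cone on $M_0$ contains an open sector of $E$. In particular $E$ is isotropic.

The Lagrangian planes containing $E$ are $E\oplus\R e^{i\phi}\mathbf n$, where $\mathbf n$ is a fixed unit vector orthogonal to $E+JE$. Exactly one of them, say $\Pi$, has an orientation calibrated by $\Omega_\Theta$. So the tangent plane of the cone equals $\Pi$ at all points of the sector.

Let $\ell$ be a real linear function on $\C^3$ which vanishes on $\Pi$. Its restriction to the cone on $M_0$ is harmonic and has zero Cauchy data on the sector. By the uniqueness part of the Cauchy--Kovalevskaya theorem and analytic continuation, this restriction is zero. Therefore $M_0\subset\Pi$. The surface $M_0$ is open and closed in the connected set $(\Pi\cap\Sph^5)\setminus S$, so $\Pi\subset\spt\cC$. Then $(0,v)\in\spt\cC$, which contradicts (a).

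\medskip
\textit{Step 2: The fibers of $\psi|_M$ are discrete.}

A fiber is a real analytic subset of $M$. If it is not discrete, it contains a regular analytic arc. After rotating $x$ and $y$ by the same element of $SO(3)$, we may assume that $\psi=(0,0,1)$ on this arc. Choose analytic coordinates $(s,t)$ on $M$ in which a piece of the arc is $\{t=0\}$. Dividing by $x_3$, we obtain an analytic immersion
\[
(s,t)\mapsto\big(x'(s,t),\,1,\,y'(s,t),\,y_3(s,t)\big),\qquad x',y'\in\R^2,
\]
into the cone, with $x'(s,0)=0$. The map $x'$ is $\psi$ written in a chart of $\Sph^2$, so $\det(x'_s,x'_t)$ does not change sign.

The symplectic form vanishes on the cone, and the position vector is tangent to the cone. Hence $x\cdot dy=y\cdot dx$ and $\sum_idx_i\wedge dy_i=0$ there. For our immersion these identities read
\begin{equation}\label{Lag}
dy_3=y'\cdot dx'-x'\cdot dy',\qquad x'_s\cdot y'_t=x'_t\cdot y'_s.
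\end{equation}
The first shows that $y_3(s,0)$ is constant. As the map is an immersion, $y'_s(s,0)\ne0$.

If $x'\equiv0$, then $y_3$ is constant and the image is an open piece of a vertical affine plane. This is excluded by Step 1. So there are an integer $k\ge1$ and an analytic map $q$ with values in $\R^2$ such that
\[
x'(s,t)=t^kq(s)+O(t^{k+1}),
\]
and $q\neq0$ on some interval, to which we restrict $s$. Comparing the coefficients of $t^{k-1}$ in the second identity of \eqref{Lag}, we find
\begin{equation}\label{perp}
q(s)\cdot y'_s(s,0)=0.
\end{equation}
On the other hand,
\[
\det(x'_s,x'_t)=k\,t^{2k-1}\det(q_s,q)+O(t^{2k}).
\]
The exponent $2k-1$ is odd and the left side does not change sign, so $\det(q_s,q)\equiv0$. Thus the direction of $q$ is constant. By \eqref{perp}, the curve $y'(s,0)$ runs along a straight line. The image of $\{t=0\}$ is therefore a vertical segment, which again contradicts Step 1.

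\medskip
\textit{Step 3: $M$ is a sphere with finitely many punctures, and $\mathfrak m=1$.}

The Jacobian of $\psi$ cannot vanish on an open set, since the rank theorem would then produce an arc in a fiber. Let $P\in M$. By Step 2 there are arbitrarily small closed discs $D$ around $P$ with $\psi(P)\notin\psi(\partial D)$. Let $W$ be a connected open neighborhood of $\psi(P)$ which misses $\psi(\partial D)$.

The degree of $\psi|_D$ is constant on $W$. The Jacobian is positive on an open subset of $D\cap\psi^{-1}(W)$, so some regular value in $W$ is attained. Since the Jacobian is nonnegative, the degree is at least one. Hence $W\subset\psi(D)$, and $\psi|_M$ is an open map.

If two points of $M$ had the same image, then every point of some open subset of $\Sph^2$ would have two preimages, contrary to \eqref{degree}. So $\psi|_M$ is a homeomorphism onto an open set, and \eqref{degree} gives $\mathfrak m=1$. The set $\psi(M\cup S)$ is compact and has full measure, so it equals $\Sph^2$. Consequently $\Sph^2\setminus\psi(M)$ is finite.

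\medskip
\textit{Step 4: $M$ is totally geodesic.}

Each end of $M$ is an annulus. Its set of limit points is a connected subset of $S$, hence a single point $P$. The monotonicity formula for $\cC$ gives $\mathrm{Area}(M\cap\bB_r(P))\le Cr^2$. Logarithmic cutoffs in $|X-P|$ therefore give functions of arbitrarily small Dirichlet energy which vanish on a fixed circle bounding the end and equal one far out in the end. So the end has infinite conformal modulus.

It follows that $M$ is conformally the Riemann sphere with finitely many points removed. The inclusion $\varphi:M\to\Sph^5$ is a conformal harmonic map of finite energy. By the removable singularity theorem of Sacks and Uhlenbeck \cite[Theorem 3.6]{SU}, it extends smoothly to the whole sphere.

The rest is the classical Hopf differential argument; compare \cite{Yuan01,Haskins}. Let $w$ be a conformal coordinate, and extend $J$ and the inner product of $\R^6$ complex linearly. We have
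\[
\varphi_{w\bar w}=-\<\varphi_w,\varphi_{\bar w}\>\varphi,\qquad\<\varphi_w,J\varphi\>=0,\qquad\<\varphi_w,J\varphi_{\bar w}\>=0.
\]
Differentiating the last two identities gives $\<\varphi_{ww},J\varphi\>=\<\varphi_{ww},J\varphi_{\bar w}\>=0$. It then follows from the first that $\partial_{\bar w}\<\varphi_{ww},J\varphi_w\>=0$. Thus $\<\varphi_{ww},J\varphi_w\>\,dw^3$ is a holomorphic cubic differential on the sphere, and it must vanish.

The complexified normal bundle of $M$ in $\Sph^5$ is spanned by $J\varphi$, $J\varphi_w$ and $J\varphi_{\bar w}$. So the second fundamental form of $M$ is zero. Hence $\cC$ is a Lagrangian plane with multiplicity one, and by (a) this plane is the graph of a symmetric matrix of norm at most $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entire}]
We may assume that $Du(0)=0$. Choose $R_j\to\infty$ and $K$ with $|Du|\le KR_j$ in $B_{R_j}$. After scaling, Lemma \ref{volume}(ii) gives $\mu(L\cap\bB_{R_j/2})\le CR_j^3$. Since $L$ is minimal, the ratio $R^{-3}\mu(L\cap\bB_R)$ is nondecreasing, and so it is bounded.

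Let $\cC$ be the limit of a subsequence of $T_j=R_j^{-1}L$ given by Lemma \ref{blowdown}. Over $B_1$, every $T_j$ lies in $\{|y|\le K\}$. Hence $\spt\cC$ does too, and (b) of Theorem \ref{cone} holds for $h$ supported in $B_1$. Dilation invariance now gives (a) and (b) in full. So $\cC$ is a plane with multiplicity one.

The ratio $R^{-3}\mu(L\cap\bB_R)$ therefore tends to $|B_1|$ as $R\to\infty$. It has the same limit as $R\to0$. By the monotonicity formula $L$ is a cone, and since it is smooth at the origin, it is a plane.
\end{proof}

\section{Convergence of Hessian at Infinity}\label{sec-hess}

In this section $u$ and $f$ satisfy the assumptions of Theorem \ref{exterior}, and $\alpha\in(0,1)$ is fixed. We use Allard's theorem \cite{Allard} in the following form; see \cite[Theorem 24.2]{Simon}.

\begin{theorem}[Allard]\label{allard}
There is $\gamma_0=\gamma_0(\alpha)>0$ such that for every $\delta>0$ one can find $\delta'>0$ with the following property. Let $L$ be a properly embedded three-dimensional $C^2$ submanifold of $\bB_r(X)$ without boundary, with
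\[
X\in L,\qquad r|H|\le\delta',\qquad\mu(L)\le(1+\delta')|B_r|.
\]
Then $L\cap\bB_{\gamma_0r}(X)$ is the graph of a map $\Phi$ over a domain of $T_XL$, and $\sup|D\Phi|+r^\alpha[D\Phi]_{C^\alpha}\le\delta$.
\end{theorem}

\begin{lemma}\label{subseq}
Every sequence $R_j\to\infty$ has a subsequence along which $D^2u(R_j\,\cdot)$ converges in $C^\alpha_{\rm loc}(\R^3\setminus\{0\})$ to a constant matrix of norm at most $K$. In particular, for all large $R$,
\begin{equation}\label{holder}
\|D^2u(R\,\cdot)\|_{C^\alpha(B_4\setminus B_{1/4})}\le C.
\end{equation}
\end{lemma}

\begin{proof}
Let $L$ be the gradient graph over $\{|x|\ge2\}$. Cover $B_{2R}\setminus B_R$ by a bounded number of balls of radius $R/4$ centered in it. For large $R$, \eqref{decay} and \eqref{linear} allow us to apply Lemma \ref{volume}(ii) on each of them after scaling. Summing over dyadic annuli, we get $\mu(L\cap\bB_R)\le CR^3$.

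By \eqref{linear}, $|x|$ and $|X|$ are comparable on $L$. So $|H|\le C|X|^{-1-\zeta}$, and Lemma \ref{blowdown} applies with $\Theta=f(\infty)$. Each $T_j$ is a graph over $\{|x|\ge2/R_j\}$ contained in $\{|y|\le K|x|\}$. Hence the limit satisfies the assumptions of Theorem \ref{cone}, and it is a plane $\Pi=\{y=Ax\}$ with multiplicity one.

On compact subsets of $\C^3\setminus\{0\}$, the mean curvature of $T_j$ tends to zero uniformly. By \eqref{lower} and the convergence of the measures, the supports converge there to $\Pi$ in the Hausdorff sense. Theorem \ref{allard} then shows that, locally away from the origin, $T_j$ is a graph over $\Pi$ whose $C^{1,\alpha}$ norm tends to zero. The plane $\Pi$ contains no nonzero vertical vector. Therefore $R_j^{-1}Du(R_jx)\to Ax$ in $C^{1,\alpha}_{\rm loc}(\R^3\setminus\{0\})$. Since the sequence was arbitrary, \eqref{holder} follows.
\end{proof}

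So far the limit may depend on the sequence. The operator is not concave, so we cannot treat second derivatives as subsolutions, as is done in \cite{LLY,BL}. We apply instead a compactness argument in the manner of \cite{Caf} to the first derivatives.

Modify $u$ in $B_2$ so that $u\in C^4(\R^3)$, and redefine $f=F(D^2u)$ there. Differentiating the equation gives
\begin{equation}\label{lin}
\mathcal Lu_k:=g^{ij}\partial_{ij}u_k=f_k\quad\text{in }\R^3,\qquad(g^{ij})=\big(I+(D^2u)^2\big)^{-1}.
\end{equation}
By \eqref{holder}, there is $\nu>0$ with $\nu I\le(g^{ij})\le I$. Below, $\ell$ denotes an affine function.

\begin{lemma}\label{improve}
There exist $\vartheta\in(0,\frac14)$ and $R_0\ge1$ such that, if $R\ge R_0$ and $\mathcal Lh=0$ in $B_R$, then
\[
\inf_\ell\sup_{B_{\vartheta R}}|h-\ell|\le\frac\vartheta2\sup_{B_R}|h|.
\]
\end{lemma}

\begin{proof}
Consider first an equation $a^{ij}h_{ij}=0$ in $B_1$ with constant coefficients $\nu I\le(a^{ij})\le I$. A solution with $|h|\le1$ differs from its first order Taylor polynomial at the origin by at most $C_0(\nu)|x|^2$ in $B_{1/2}$. Fix $\vartheta<\frac14$ with $C_0\vartheta\le\frac14$.

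Suppose that the assertion fails for some $R_j\to\infty$ and some solutions $h_j$ with $\sup|h_j|=1$. By the Krylov--Safonov estimate \cite[Corollary 9.24]{GT}, a subsequence of $h_j(R_j\,\cdot)$ converges locally uniformly in $B_1$. By Lemma \ref{subseq} and the Schauder estimates, the limit solves an equation with constant coefficients in $B_1\setminus\{0\}$. It is bounded, so the singularity at the origin is removable. The limit is therefore within $\vartheta/4$ of an affine function on $B_\vartheta$. This is a contradiction for large $j$.
\end{proof}

\begin{theorem}\label{limit}
There exist $\varepsilon>0$ and $A\in\mathtt{Sym}(3)$ with $F(A)=f(\infty)$ such that
\[
|D^2u(x)-A|\le C|x|^{-\varepsilon},\quad|x|\ge2.
\]
\end{theorem}

\begin{proof}
Let $\varepsilon=\min\{\zeta,\nu,\frac12\}$ and $\<x\>=\sqrt{1+|x|^2}$. Then
\[
\mathcal L\<x\>^{1-\varepsilon}=(1-\varepsilon)\<x\>^{-1-\varepsilon}g^{ij}\Big(\delta_{ij}-(1+\varepsilon)\frac{x_ix_j}{\<x\>^2}\Big)\ge\frac\nu2\<x\>^{-1-\varepsilon},
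\]
while $|Df|\le C\<x\>^{-1-\varepsilon}$. Fix $k\in\{1,2,3\}$. For $R\ge1$, let $v_R$ solve $\mathcal Lv_R=f_k$ in $B_R$ with zero boundary values. The comparison principle gives $|v_R|\le CR^{1-\varepsilon}$.

Define
\[
e(R)=\frac1R\min_\ell\sup_{B_R}|u_k-\ell|,
\]
and let $\ell_R$ be a minimizer. By \eqref{linear}, $e(R)$ is bounded for $R\ge1$. Lemma \ref{improve}, applied to $u_k-\ell_R-v_R$, yields
\[
e(\vartheta R)\le\tfrac12e(R)+CR^{-\varepsilon},\quad R\ge R_0.
\]
Hence $e(R)\le2^{-N}e(\vartheta^{-N}R)+CR^{-\varepsilon}$ for every $N$, with $C$ independent of $N$. Letting $N\to\infty$, we get $e(R)\le CR^{-\varepsilon}$.

It follows that $|D\ell_{2R}-D\ell_R|\le CR^{-\varepsilon}$ and $|\ell_R(0)-u_k(0)|\le CR^{1-\varepsilon}$. Summing over dyadic radii, we find $A_k\in\R^3$ such that
\[
|u_k(x)-A_k\cdot x|\le C|x|^{1-\varepsilon},\quad|x|\ge2.
\]
By \eqref{decay} and \eqref{holder}, the Schauder estimates apply to \eqref{lin} on rescaled annuli with uniform constants. They give $|Du_k-A_k|\le C|x|^{-\varepsilon}$. The matrix $A$ with rows $A_k$ is the limit of $D^2u$, so it is symmetric and satisfies $F(A)=f(\infty)$.
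\end{proof}

\section{Proof of Theorem \ref{exterior}}\label{sec-exp}

Once Theorem \ref{limit} is known, the lower order terms are found by the bootstrap argument of \cite{CL,BLZ}. We give the details for all $\zeta>0$.

\begin{lemma}\label{poisson}
Let $w$ be a $C^2$ function outside a ball of $\R^3$. Assume that $w=o(|x|^2)$ and $\Delta w=O(|x|^{-s})$ for some $s>0$. Then $w-\ell=O(\rho_s)$ for some affine function $\ell$.
\end{lemma}

\begin{proof}
For a large fixed $r_0$, let
\[
P(x)=-\frac1{4\pi}\int_{|z|>r_0}\Big(\frac1{|x-z|}-\Gamma_s(x,z)\Big)\Delta w(z)\,dz,
\]
where
\[
\Gamma_s(x,z)=\begin{cases}0,&s>2,\\ |z|^{-1},&1<s\le2,\\ |z|^{-1}+(x\cdot z)|z|^{-3},&0<s\le1.\end{cases}
\]
By Taylor's formula, the region $|z|\ge2|x|$ contributes $O(|x|^{2-s})$. The region $|x|/2\le|z|\le2|x|$ contributes the same order. In the three cases, the contribution of $r_0<|z|<|x|/2$ is at most a constant times
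\[
\frac1{|x|}\int_{r_0}^{|x|}r^{2-s}dr,\qquad\int_{r_0}^{|x|}r^{1-s}dr,\qquad|x|\int_{r_0}^{|x|}r^{-s}dr,
\]
respectively. Thus $P=O(\rho_s)$. The function $w-P$ is harmonic near infinity and is $o(|x|^2)$. Its expansion in spherical harmonics shows that it equals an affine function plus $O(|x|^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exterior}]
Let $A$ be given by Theorem \ref{limit}, and put $w=u-\frac12x^TAx$. Then
\begin{equation}\label{diff}
\bar a^{ij}w_{ij}=f-f(\infty),\qquad\bar a^{ij}=\int_0^1F^{ij}(A+tD^2w)\,dt,
\end{equation}
where $F^{ij}$ are the derivatives of $F$ with respect to the matrix entries. By \eqref{holder}, the coefficients $\bar a^{ij}$ are uniformly elliptic and are uniformly bounded in $C^\alpha$ on rescaled annuli.

Suppose that $D^2w=O(|x|^{-s})$. This is true for $s=\varepsilon$. Taylor's formula gives
\[
F^{ij}(A)w_{ij}=O(|x|^{-s'}),\qquad s'=\min\{\zeta,2s\}.
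\]
After a linear change of variables, Lemma \ref{poisson} provides an affine function $\ell$ with $w-\ell=O(\rho_{s'})$. The Schauder estimates for \eqref{diff} then give $D^2w=O(|x|^{-2}\rho_{s'})$.

As long as $2s\le\min\{\zeta,3\}$, we may therefore replace $s$ by $\frac32s$. After finitely many steps we have $2s>\min\{\zeta,3\}$. At that point $\rho_{s'}=\rho_\zeta$, and we obtain \eqref{expansion} for $k=0$.

Finally, by \eqref{decay}, \eqref{holder} and the Schauder estimates for the differentiated equation, $D^2u$ is uniformly bounded in $C^{m-1,\alpha}$ on rescaled annuli. The same is then true of $\bar a^{ij}$. The higher order Schauder estimates for \eqref{diff}, applied to $w-\ell$, give \eqref{expansion} for all $k\le m+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tau}]
For a classical solution no eigenvalue equals $-(a+b)$. The exterior domain is connected, so the number $d$ of eigenvalues below $-(a+b)$ is constant. The difference $\arctan\frac{t-1}{t+1}-\arctan t$ equals $-\frac\pi4$ for $t>-1$ and $\frac{3\pi}4$ for $t<-1$. Hence, as in \cite{Warren,BL}, the function $v=\frac1b(u+\frac a2|x|^2)$ satisfies
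\[
F(D^2v)=\frac{b}{\sqrt{a^2+1}}f+\frac{3\pi}4-d\pi.
\]
The result follows from Theorem \ref{exterior} applied to $v$.
\end{proof}

\section{Interior Estimates}\label{sec-int}

At subcritical phases the gradient is not controlled by the oscillation \cite{FLW}. We show that it is controlled by its $L^p$ norm for every $p>1$, and we deduce Theorem \ref{weak}. We then give the local counterpart of Theorem \ref{entire}.

\begin{theorem}[Interior Gradient Estimate]\label{gradient}
Let $1<p\le2$ and $u\in C^4(\overline{B_2})$. Assume that $f=F(D^2u)$ satisfies $\cos f\ge\kappa>0$ and $|Df|\le\Lambda$. Then
\[
\sup_{B_1}|Du|\le C(p,\kappa,\Lambda)\Big(1+\int_{B_2}|Du|^pdx\Big)^{\frac1{p-1}}.
\]
\end{theorem}

\begin{proof}
Put $E=1+\int_{B_2}|Du|^pdx$ and $G(r)=\max_{\overline{B_r}}|Du|$. Let $1\le r<s\le2$ and $\delta=\frac{s-r}2$. By Lemma \ref{volume}(i),
\begin{equation}\label{vol2}
\int_{B_{r+\delta}}V\,dx\le C+C\delta^{-2}E\,G(s)^{2-p}.
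\end{equation}

At some point of $B_1$ we have $|Du|\le E^{1/p}$. If $G(r)>E^{1/p}$, then $|Du|$ takes every value between $E^{1/p}$ and $G(r)$ on $\overline{B_r}$. So there are at least $(G(r)-E^{1/p})/(2\delta)$ points of the graph over $\overline{B_r}$ whose mutual distances are at least $2\delta$. The balls of radius $\delta$ around them are disjoint and lie over $B_{r+\delta}$. From \eqref{lower}, \eqref{vol2} and Young's inequality we get
\[
G(r)\le E^{1/p}+C\delta^{-2}+C\delta^{-4}E\,G(s)^{2-p}\le\frac12G(s)+C(s-r)^{-\frac4{p-1}}E^{\frac1{p-1}}.
\]
This inequality also holds when $G(r)\le E^{1/p}$.

Choose $t\in(0,1)$ with $t^{4/(p-1)}>\frac12$, and iterate along the radii $2-t^i$, $i\ge0$. The resulting series converges and $G(2)$ is finite, so $G(1)\le CE^{1/(p-1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
By H\"older's inequality we may assume $p\le2$. Suppose that (i) holds. For large $|x|$, we apply Theorem \ref{gradient} on $B_{|x|/2}(x)$ after scaling. The constants $\kappa$ and $\Lambda$ are uniform, by \eqref{decay} and $|f(\infty)|<\frac\pi2$. This gives \eqref{linear}. In the same way, the integral condition for entire solutions implies \eqref{liminf}.

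Now suppose that (ii) holds. Modify $u$ in $B_2$ so that $u\in C^4(\R^3)$. For a large constant $C$, the function $v=u+C|x|^2$ is subharmonic and is bounded above by a multiple of $1+|x|^2$. Its average over any ball centered at the origin is at least $v(0)$. Hence $\int_{B_{8R}}|v|\,dx\le CR^5$ for $R\ge1$. Testing with a cutoff function gives $\int_{B_{4R}}\Delta v\,dx\le CR^3$.

In $B_{4R}$, write $v$ as the Newtonian potential of $\Delta v|_{B_{4R}}$ plus a harmonic function. The gradient of the Newtonian kernel is locally in $L^p$ for $p<\frac32$. Using also the interior estimates for the harmonic part, we obtain
\[
\int_{B_{2R}}|Dv|^pdx\le CR^{3+p},\qquad1<p<\tfrac32.
\]
So (i) holds.
\end{proof}

Yuan \cite{Yuan01} proved that in dimension three a bound for $D^2u$ in a ball implies an interior $C^{2,\alpha}$ estimate. By \cite{WdY13}, a bound for $Du$ does not. Theorem \ref{cone} shows that a Lipschitz bound for $Du$ at a single point is enough.

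\begin{theorem}[Interior Hessian Estimate]
For every $K>0$ and $\alpha\in(0,1)$ there exist $r>0$ and $C$ with the following property. If $u\in C^4(B_2)$ solves \eqref{SL} with any constant phase and
\[
|Du(x)-Du(0)|\le K|x|\quad\text{in }B_2,
\]
then $\|D^2u\|_{C^\alpha(B_r)}\le C$.
\end{theorem}

\begin{proof}
Suppose not. Then there are such solutions $u_j$, with $Du_j(0)=0$ and phases $\Theta_j\to\Theta$, for which $\|D^2u_j\|_{C^\alpha(B_{1/j})}\ge j$.

By Lemma \ref{volume}(ii), their gradient graphs $L_j$ over $B_1$ have bounded volume. As in Lemma \ref{blowdown}, a subsequence converges in $B_1\times\R^3$, as currents and as measures, to a current $T$ without boundary which is calibrated by $\Omega_\Theta$. Over $B_1$, this current has properties (a), (b) and (c) of Theorem \ref{cone}. It is area minimizing, so it has a tangent cone at the origin, and this cone inherits the same properties. By Theorem \ref{cone}, the density of $T$ at the origin is one.

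Given $\delta>0$, we can therefore fix $r_1>0$ such that Theorem \ref{allard} applies to $L_j$ in $\bB_{r_1}$ for all large $j$. The plane $T_0L_j$ is the graph of $D^2u_j(0)$, whose norm is at most $K$. The part of $L_j$ over $B_r$ lies in $\bB_{\gamma_0r_1}$ once $r\sqrt{1+K^2}<\gamma_0r_1$. If $\delta$ is small in terms of $K$, we conclude that $D^2u_j$ is bounded in $C^\alpha(B_r)$ uniformly in $j$. This is a contradiction.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Allard} W. K. Allard. On the first variation of a varifold. \emph{Ann. of Math. (2)}, 95:417--491, 1972.

\bibitem{BLZ} J. Bao, H. Li, and L. Zhang. Monge--Amp\`ere equation on exterior domains. \emph{Calc. Var. Partial Differential Equations}, 52:39--63, 2015.

\bibitem{BL} J. Bao and Z. Liu. Asymptotic behavior at infinity of solutions of Lagrangian mean curvature equations. arXiv preprint, January 2020.

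\bibitem{Barbosa} J. L. M. Barbosa. An extrinsic rigidity theorem for minimal immersions from $S^2$ into $S^n$. \emph{J. Differential Geom.}, 14:355--368, 1979.

\bibitem{BR} C. Bellettini and T. Rivi\`ere. The regularity of special Legendrian integral cycles. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 11:61--142, 2012.

\bibitem{BOS} A. Bhattacharya, G. Orriols, and A. Skorobogatova. Sharp partial regularity of Hamiltonian stationary and special Lagrangian graphs. arXiv:2608.27324, 2026.

\bibitem{Caf} L. A. Caffarelli. Interior a priori estimates for solutions of fully nonlinear equations. \emph{Ann. of Math. (2)}, 130:189--213, 1989.

\bibitem{CL} L. A. Caffarelli and Y. Y. Li. An extension to a theorem of J\"orgens, Calabi, and Pogorelov. \emph{Comm. Pure Appl. Math.}, 56:549--583, 2003.

\bibitem{DSS} C. De Lellis, E. Spadaro, and L. Spolaor. Regularity theory for 2-dimensional almost minimal currents III: Blowup. \emph{J. Differential Geom.}, 116:125--185, 2020.

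\bibitem{Ding} Q. Ding. Liouville type theorems and Hessian estimates for special Lagrangian equations. arXiv:1912.00604, 2019.

\bibitem{Fan} Z. Fan. Geometric regularity for semi-convex viscosity solutions to the special Lagrangian equation. arXiv:2609.07458, 2026.

\bibitem{FLW} Z. Fan, C. Li, and Z. Wang. Failure of interior H\"older and gradient estimates for the subcritical special Lagrangian equation. arXiv:2609.01531, 2026.

\bibitem{FC} D. Fischer-Colbrie. Some rigidity theorems for minimal submanifolds of the sphere. \emph{Acta Math.}, 145:29--46, 1980.

\bibitem{GT} D. Gilbarg and N. S. Trudinger. \emph{Elliptic partial differential equations of second order}. Springer-Verlag, Berlin, second edition, 1983.

\bibitem{HL} R. Harvey and H. B. Lawson, Jr. Calibrated geometries. \emph{Acta Math.}, 148:47--157, 1982.

\bibitem{Haskins} M. Haskins. Special Lagrangian cones. \emph{Amer. J. Math.}, 126:845--871, 2004.

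\bibitem{CLi} C. Li. Nonpolynomial entire solutions of the special Lagrangian equation with critical phase. arXiv:2611.34517, 2026.

\bibitem{LW} C. Li and W. Wei. Sharp small-height estimates for subcritical special Lagrangian equations in dimension three. arXiv:2610.01986, 2026.

\bibitem{LLY} D. Li, Z. Li, and Y. Yuan. A Bernstein problem for special Lagrangian equations in exterior domains. \emph{Adv. Math.}, 361:106927, 2020.

\bibitem{LB} Z. Liu and J. Bao. Asymptotic expansion at infinity of solutions of special Lagrangian equations. \emph{J. Geom. Anal.}, 32, 2022.

\bibitem{NV10} N. Nadirashvili and S. Vl\u adu\c t. Singular solution to special Lagrangian equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 27:1179--1188, 2010.

\bibitem{NV13} N. Nadirashvili and S. Vl\u adu\c t. Homogeneous solutions of fully nonlinear elliptic equations in four dimensions. \emph{Comm. Pure Appl. Math.}, 66:1653--1662, 2013.

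\bibitem{SU} J. Sacks and K. Uhlenbeck. The existence of minimal immersions of 2-spheres. \emph{Ann. of Math. (2)}, 113:1--24, 1981.

\bibitem{Simon} L. Simon. \emph{Lectures on geometric measure theory}. Centre for Mathematical Analysis, Australian National University, Canberra, 1983.

\bibitem{WdY13} D. Wang and Y. Yuan. Singular solutions to special Lagrangian equations with subcritical phases and minimal surface systems. \emph{Amer. J. Math.}, 135:1157--1177, 2013.

\bibitem{WdY14} D. Wang and Y. Yuan. Hessian estimates for special Lagrangian equations with critical and supercritical phases in general dimensions. \emph{Amer. J. Math.}, 136:481--499, 2014.

\bibitem{Warren} M. Warren. Calibrations associated to Monge--Amp\`ere equations. \emph{Trans. Amer. Math. Soc.}, 362:3947--3962, 2010.

\bibitem{Warren16} M. Warren. Nonpolynomial entire solutions to $\sigma_k$ equations. \emph{Comm. Partial Differential Equations}, 41:848--853, 2016.

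\bibitem{WY08} M. Warren and Y. Yuan. A Liouville type theorem for special Lagrangian equations with constraints. \emph{Comm. Partial Differential Equations}, 33:922--932, 2008.

\bibitem{WY09} M. Warren and Y. Yuan. Hessian estimates for the sigma-2 equation in dimension 3. \emph{Comm. Pure Appl. Math.}, 62:305--321, 2009.

\bibitem{WY10} M. Warren and Y. Yuan. Hessian and gradient estimates for three dimensional special Lagrangian equations with large phase. \emph{Amer. J. Math.}, 132:751--770, 2010.

\bibitem{Yuan01} Y. Yuan. A priori estimates for solutions of fully nonlinear special Lagrangian equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 18:261--270, 2001.

\bibitem{Yuan02} Y. Yuan. A Bernstein problem for special Lagrangian equations. \emph{Invent. Math.}, 150:117--125, 2002.

\bibitem{Yuan06} Y. Yuan. Global solutions to special Lagrangian equations. \emph{Proc. Amer. Math. Soc.}, 134:1355--1358, 2006.

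\end{thebibliography}

\end{document}
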